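\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\Ag}{\mathscr A}
\newcommand{\Ss}{\mathscr S}
\newcommand{\Ps}{\mathscr P}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}

\newtheorem{lem}{Lemma}[section]
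\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{propS}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newtheorem{construction}[lem]{Construction}
\newtheorem*{rkS}{Remark}

\title[Shtukas on minimal compactifications]{Canonical extensions of $p$-adic shtukas on minimal compactifications of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mao and Wu extended the $p$-adic shtuka on the canonical integral model of an abelian-type Shimura variety to a log shtuka on toroidal compactifications. We prove that at infinite level the extension already exists on the integral \emph{minimal} compactification, as an ordinary shtuka and without any blow-up. The prime and the quasi-parahoric level are arbitrary. We also prove that no smaller model carries the shtuka. At finite level we deduce that a compactification with relative normal crossings boundary carries the log shtuka if and only if it maps to the minimal compactification. This contains the toroidal theorem and adds a converse. For Hodge type the tower of $p$-power levels is large enough; for $\PGSp_6$ we show that it is not.
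\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $(G,X)$ be a Shimura datum, $p$ a prime, $E$ the completion of the reflex field at a place above $p$, and $\GG$ a quasi-parahoric model of $G_{\Q_p}$. Put $K=\GG(\Z_p)K^p$ with $K^p$ neat. The $E$-variety $\Sh_K$ carries a de Rham $\GG^c(\Z_p)$-torsor $\mathbb P_K$, and hence a $\GG^c$-shtuka. Pappas and Rapoport conjectured that it spreads out to a shtuka $\Ps_K$ on a canonical integral model $\Ss_K$. For abelian type this is now a theorem \cite{PR24,DvHKZ26,DY25,MW26}.

Toroidal and minimal compactifications $\Ss_K^\Sigma\to\Ss_K^{\min}$ of these models were built in \cite{FC90,Mad19,Wu25}. Mao and Wu proved that they are canonical, and that $\Ps_K$ extends to a log shtuka on $\Ss_K^\Sigma$ for smooth projective $\Sigma$ \cite[Theorems D and E]{MW26}. For smooth models of Hodge type there is a log prismatic version due to Inoue \cite{Ino25}.

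The minimal compactification receives no shtuka in \cite{MW26}. As is pointed out there, none should be expected at finite level. In characteristic zero the obstruction disappears at infinite level, where the Hodge--Tate period map is defined on the minimal compactification \cite{Sch15,HJ23}. This leaves the integral problem open.

\textbf{Q}: Which integral compactifications carry an extension of $\Ps_K$, and is there a smallest one?

We address this in three steps, for all data of abelian type, all $p$ and all $\GG$.
\begin{enumerate}
\item We extend the shtuka to $\Ss_K^{\min}$ at infinite level.
\item We show that this model is final among those carrying an extension.
\item We return to finite level and decide which normal crossings compactifications carry a log shtuka.
\end{enumerate}
From now on $(G,X)$ is of abelian type, and $\Ss_K\subset\Ss_K^{\min}$ are the models of \cite[Theorem D]{MW26}.

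\subsubsection*{Shtukas on the minimal compactification}
A map $\pi$ from a diamond to the flag variety $\Fl_G$ defines a $\GG^c$-shtuka $\Ps(\pi)$ with trivialized \'etale realization. On a cover of $\Sh_K$ trivializing $\mathbb P_K$, the shtuka is $\Ps(\pi_\HT)$.

\begin{thmA}[Theorem \ref{thm-main}]
There is a pro-finite \'etale cover $\Sh^\natural\to\Sh_K$, trivializing $\mathbb P_K$, with the following property. Let $\Ss^\natural$ be the normalization of $\Ss_K^{\min}$ in $\Sh^\natural$. Then $\pi_\HT$ extends to the generic fiber of $\Ss^\natural$, and $\Ps(\pi_\HT)$ extends uniquely to a $\GG^c$-shtuka $\Ps^{\min}$ on $\Ss^\natural$ bounded by $\mu^c$.

If $(G,X)$ is of Hodge type and $K^p$ is small enough, one may take $\Sh^\natural=\Sh_{K^p}:=\varprojlim_{K_p'}\Sh_{K_p'K^p}$.
\end{thmA}

In general $\Sh^\natural$ is a finite union of geometric components of such Hodge-type towers. In the Siegel case the theorem says that the universal $p$-divisible group extends across the Satake boundary, over every perfectoid ring mapping to $\Ss^\natural$. At a boundary point of characteristic $p$ with abelian part $B$ of dimension $g-r$, its fiber is $\mu_{p^\infty}^r\times B[p^\infty]\times(\Q_p/\Z_p)^r$.

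The formal models on which $\pi_\HT$ itself extends involve blow-ups \cite{Sch15,PS16}. Theorem A shows that the shtuka needs none. The local input is that the Hodge--Tate filtration of a degenerating abelian variety depends only on its weight filtration and its abelian part. This is due to Scholze \cite[\S III.3]{Sch15}, and it also underlies the study of compactified Igusa varieties and stacks in \cite{CS24,Zha26}. We use it to write down a split $p$-divisible group on the completion of the minimal compactification along each stratum. These pieces are then glued by flat descent.

\subsubsection*{A mapping property}
A \emph{normal tower} is a cofiltered limit of normal, flat, separated $\Z_p$-schemes of finite type, along finite surjections that send generic points to generic points. For instance, $\Ss^\natural$ is one.

\begin{thmB}[Theorem \ref{thm-map}]
Let $T$ be a normal tower over $\OO_E$, and let $f:T_\eta\to\Ss^\natural_\eta$ be a morphism of generic fibers. Then $f$ extends to $T\to\Ss^\natural$ if and only if $f^*\Ps(\pi_\HT)$ extends to a shtuka on $T$.
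\end{thmB}

Thus $\Ss_K^{\min}$ is determined by its generic fiber and the period map, with no reference to boundary charts. For open models at hyperspecial level, mapping properties of a similar kind are proved in \cite{BST24,MY26}. Our proof, like the one in \cite{BST24}, rules out exceptional curves in a graph.

\subsubsection*{Log shtukas at finite level}
Let $T$ be a separated $\OO_E$-scheme of finite type with a divisor $D$. Call $(T,D)$ a \emph{relative normal crossings pair} if it is \'etale locally isomorphic to $(B\times\mathbb A^r,\{t_1\cdots t_r=0\})$. Here $B$ is normal, flat and of finite type over $\OO_E$, with smooth generic fiber.

\begin{thmC}[Theorem \ref{thm-log}]
Let $(T,D)$ be a relative normal crossings pair, and let $f:T\smallsetminus D\to\Ss_K$ be a morphism. Then $f^*\Ps_K$ extends to a log shtuka on $(T,D)$ if and only if $f$ extends to a morphism $T\to\Ss_K^{\min}$.
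\end{thmC}

The case $T=\Ss_K^\Sigma$ is \cite[Theorem E(2)]{MW26} for abelian type, which we do not use. In Theorem C there is no cone decomposition, and $T$ need not map to a toroidal compactification.

One might hope to take $\Sh^\natural=\Sh_{K^p}$ always, or to descend at least the special fiber of $\Ps^{\min}$ to finite level. Both statements are false.

\begin{propS}[Proposition \ref{prop-sharp}]
For $\GSp_6$, the special fiber of $\Ps^{\min}$ descends equivariantly to no finite level. For $\PGSp_6$, Theorem A fails with $\Sh_{K^p}$ in place of $\Sh^\natural$, at every prime $p$.
\end{propS}

\begin{rkS}
Our proofs pass through Siegel modular varieties. They cover the range in which the results of \cite{MW26} are unconditional. They do not treat the other Shimura data that \cite{MW26} handles under axioms.
\end{rkS}

\subsubsection*{Structure of the article}
Section \ref{sec-general} contains the descent results for shtukas. The Siegel case of Theorem A is proved in Section \ref{sec-siegel}, and the general case in Section \ref{sec-ab}. Section \ref{sec-map} proves Theorem B. Section \ref{sec-finite} proves Theorem C and gives the counterexamples.

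\subsubsection*{Notation and conventions}
Schemes are quasi-compact and separated. For a $\Z_p$-scheme $Z$ we write $Z_\eta$ and $Z_s$ for its fibers and $Z^\diamond$ for its small diamond. We put $Z^\diamond_\eta=Z^\diamond\times_{\Spd\Z_p}\Spd\Q_p$. A \emph{shtuka on $Z$} is a shtuka on $Z^\diamond$, and its \emph{generic fiber} is its restriction to $Z_\eta^\diamond$. Perfectoid rings are integral perfectoid rings, and $C$ is the completion of $\ov\Q_p$. The notation $G^c,\GG^c,\mu^c$, the signs, and the definition of log shtukas are those of \cite{MW26}.

\section{Shtukas on normal schemes of infinite type}\label{sec-general}

\subsection{Recollections}
We use four known facts.
\begin{enumerate}
\item[(S1)] A $\GG$-shtuka on $\Spec A$ is the same as a compatible system of Breuil--Kisin--Fargues modules over the perfectoid $A$-algebras $R$. These are $\GG$-torsors $M$ over $W(R^\flat)$ with an isomorphism $\varphi^*M[1/\xi]\cong M[1/\xi]$. The same holds for vector shtukas and their morphisms \cite{Gut23}.

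\item[(S2)] A \emph{test ring} is a $p$-complete valuation ring of rank at most one with algebraically closed fraction field. An affine morphism $Z'\to Z$ is a \emph{cover} if every point of $Z$ with values in a test ring lifts to $Z'$ after an extension of test rings. Faithfully flat maps and integral surjections are covers. Shtukas and their morphisms descend along covers, and equality of morphisms can be checked on test rings. This is $p$-complete arc descent \cite{Ito23}.

\item[(S3)] Let $\HH$ be a quasi-parahoric model of a reductive group $H$, and fix a minuscule conjugacy class of cocharacters with flag variety $\Fl_H$. On a diamond over the reflex field, an $\HH(\Z_p)$-torsor with an equivariant map to $\Fl_H$ defines an $\HH$-shtuka, and this functor is fully faithful \cite[Prop.~2.5.3]{PR24}, \cite[\S3.3]{DvHKZ26}. The trivial torsor and a map $\pi$ to $\Fl_H$ give the shtuka $\Ps(\pi)$. In characteristic zero the \'etale realization of vector shtukas is faithful.

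\item[(S4)] Let $C'/\Q_p$ be complete and algebraically closed. Passage to the generic fiber is an equivalence for vector shtukas on $\Spec\OO_{C'}$ (Fargues; \cite[Thm.~14.1.1]{SW20}). The same holds for $\HH$-shtukas if $\HH$ is parahoric \cite{Ans22}, \cite[Prop.~2.4.6]{PR24}.
\end{enumerate}
An \emph{extension} of $\Ps(\pi)$ to $Z$ is a shtuka on $Z$ together with an isomorphism of its generic fiber with $\Ps(\pi)$.

\subsection{Saturated rings}

\begin{definition}
A $p$-torsion-free ring $A$ is \emph{saturated} if it contains every $a\in A[1/p]$ whose powers all lie in $p^{-m}A$ for a single $m$.
\end{definition}

A saturated ring is integrally closed in $A[1/p]$. Its $p$-adic completion $\widehat A$ is again saturated, because $\widehat A[1/p]/\widehat A=A[1/p]/A$. A filtered union $A$ of saturated rings $A_i$ along integral inclusions is saturated, because $A\cap A_i[1/p]=A_i$.

In the next two lemmas, $A=\varinjlim_{i\ge0}A_i$ is a filtered union of normal noetherian $p$-torsion-free rings along finite inclusions.

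\begin{lem}\label{lem-sat}
If $B$ is a flat $A_0$-algebra with geometrically reduced fibers, then $A\otimes_{A_0}B$ is saturated.
\end{lem}
\begin{proof}
By the remarks above we may assume $A=A_0$. Normality gives an exact sequence
\[
0\to A\to A[1/p]\to\textstyle\bigoplus_{\mathfrak p}A_{\mathfrak p}[1/p]/A_{\mathfrak p},
\]
where $\mathfrak p$ runs over the minimal primes above $p$. Tensoring with $B$, we reduce to the case where $A$ is a discrete valuation ring with uniformizer $\varpi$. Suppose that $c/\varpi^k$ has bounded powers, with $c\in B$ and $k>0$. Then $c^n\in\varpi B$ for large $n$. As $B/\varpi$ is reduced, $c\in\varpi B$. We conclude by induction on $k$.
\end{proof}

\begin{lem}\label{lem-dense}
Let $U\subset\Spec A_0$ be open, with dense preimage in every $\Spec A_i$. Then the rank-one points of $\Spa(A[1/p],A)$ lying over $U$ are dense.

Consequently, two maps from $(\Spec A)^\diamond_\eta$ to a projective variety agree if they agree at the geometric points above these. The same test decides whether a map lands in a given closed subvariety.
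\end{lem}
\begin{proof}
A nonempty rational subset is given by inequalities $|f_j|\le|g|$, where $f_1,\dots,f_n,g$ generate an open ideal of some $A_i$. In the noetherian ring $A'=A_i[f_j/g]\subset A_i[1/g]$, the element $p$ is neither a unit nor a zero divisor. Localize $A'$ at a minimal prime above $p$. By Krull--Akizuki, the result is dominated by a discrete valuation supported at a generic point of $\Spec A_i$. Any extension of this valuation to $A$ is a point of the required kind. The consequences follow because the conditions in question are closed.
\end{proof}

\begin{lem}\label{lem-prod}
Let $\Spec A$ be a normal tower, let $\Omega$ be its set of $\ov\Z_p$-points, and put $V=\prod_\Omega\OO_C$. Then $\Omega$ is dense in $\Spa(A[1/p],A)$ for the constructible topology, and $\Spec V\to\Spec A$ is a cover.
\end{lem}
\begin{proof}
A nonempty constructible subset is pulled back from finite level. There it contains a classical point \cite[\S4]{Hub93}, which lifts to $A$ by integrality. This gives the density. The spectral map $\Spa(V[1/p],V)\to\Spa(A[1/p],A)$ has constructibly closed image, so it is surjective. Thus every point of $\Spec A$ with values in a $p$-complete valuation ring of mixed characteristic lifts after extension. As $A$ is $\Z_p$-flat, a point with values in a test ring of characteristic $p$ is, after extension, a subquotient of such a point. So it lifts as well.
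\end{proof}

\subsection{Extending morphisms}
The next result is \cite[Thm.~2.7.7]{PR24} without its finiteness hypothesis. The proof follows the same lines.

\begin{prop}\label{prop-ff}
If $A$ is saturated, passage to the generic fiber is fully faithful on vector shtukas and on $\GG$-shtukas over $\Spec A$. In particular this holds over every normal tower.
\end{prop}
\begin{proof}
By the Tannakian formalism we need only treat vector shtukas. We may assume that $A$ is $p$-complete. Let $M_1,M_2$ be shtukas, and let $g$ be a morphism between their generic fibers.

Suppose first that $A$ is perfectoid, and let $\varpi\in A^\flat$ be a pseudo-uniformizer. Put $N=\operatorname{Hom}(M_1(A),M_2(A))$, a direct summand of a finite free $W(A^\flat)$-module. Completing $g$ along $p=0$ gives an element of $N\otimes W(A^\flat[1/\varpi])$, and this element determines $g$. By (S4), the Teichm\"uller coefficients of its coordinates have absolute value at most $1$ at every rank-one point. They are therefore power-bounded, so they lie in $A^\flat$. Hence $g$ comes from a unique element of $N$. That element commutes with Frobenius, since it does so over $W(A^\flat[1/\varpi])$.

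In general, \cite[Lem.~15.3]{Sch17} provides a filtered system of finite \'etale $\Pi_i$-torsors over $A[1/p]$ whose uniformly completed union is perfectoid. Let $A_i$ be the integral closure of $A$ in the $i$-th torsor. If $b\in A_i[1/p]$ has bounded powers, so do the coefficients of $\prod_{\sigma\in\Pi_i}(X-\sigma b)$. These coefficients thus lie in $A$, and $b\in A_i$. So $A'=(\varinjlim A_i)^\wedge$ is saturated and perfectoid, and it covers $A$.

By the first case, $g$ extends uniquely to a morphism $g'$ over $A'$. By uniqueness, $g'$ is invariant under $\varprojlim\Pi_i$. Since $A_i^{\Pi_i}=A$, two maps from $A'$ to a test ring that agree on $A$ differ by an element of $\varprojlim\Pi_i$. The two pullbacks of $g'$ to $A'\otimes_AA'$ therefore agree, and $g'$ descends.
\end{proof}

\begin{cor}\label{cor-flat}
Let $T=\varprojlim_{i\ge0}T_i$ be a normal tower. Let $T_0'\to T_0$ be affine and faithfully flat with geometrically reduced fibers, and put $T'=T\times_{T_0}T_0'$. If a shtuka on $T_\eta^\diamond$ extends to $T'$, then it extends to $T$.
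\end{cor}
\begin{proof}
By Lemma \ref{lem-sat}, the double and triple products of $T'$ over $T$ are locally spectra of saturated rings. By Proposition \ref{prop-ff}, the descent datum and its cocycle condition extend from the generic fiber. Apply (S2).
\end{proof}

\begin{lem}\label{lem-bound}
An extension of $\Ps(\pi)$ to a normal tower $T$ is bounded by the given cocharacter.
\end{lem}
\begin{proof}
We may assume $T$ affine. The $v$-sheaf local model is closed in the affine Grassmannian, and its special fiber comes from a closed subscheme of the Witt vector Grassmannian \cite{AGLR22}. So it suffices to check the bound on a dense subset of $T_s$. By Lemma \ref{lem-prod}, the reductions of $\OO_C$-points form such a subset. The bound holds there because $\Spd C$ is dense in $\Spd\OO_C$.
\end{proof}

\subsection{Quotients}\label{subsec-quot}
Let $T$ be a normal tower and $U\subset T_\eta$ a dense open subscheme. Let $\wt T$ be the normalization of $T$ in a pro-finite \'etale $\Pi$-torsor over $U$. It is a normal tower with $\wt T/\Pi=T$. Suppose that we are given
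\begin{itemize}
\item a continuous homomorphism $\rho:\Pi\to\GG(\Z_p)$,
\item a $\rho$-equivariant map $\pi:\wt T^\diamond_\eta\to\Fl_G$,
\item an extension $M$ of $\Ps(\pi)$ to $\wt T$.
\end{itemize}
Proposition \ref{prop-ff}, applied to $\Pi\times\wt T$ and $\Pi^2\times\wt T$, makes $M$ a $\Pi$-equivariant shtuka.

Let $I_t\subset\Pi$ be the inertia group of a point $t\in\wt T$. We say that $M$ is \emph{unramified at $t$} in two cases: if $t\in\wt T_\eta$ and $\rho(I_t)=1$, or if $t\in\wt T_s$ and $I_t$ acts trivially on the fiber $M_t$.

\begin{prop}\label{prop-quot}\leavevmode
\begin{enumerate}
\item Let $t\in\wt T_s$ be a specialization of a point $u$ at which $M$ is unramified. Then $I_u\subset I_t$ acts trivially on $M_t$.
\item If $M$ is unramified everywhere, then it descends to $T$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $M$ is unramified at $u$, and let $Z$ be the reduced closure of $u$. The group $I_u$ acts trivially on $Z$, so it acts on $M|_Z$ by automorphisms. We claim that these are trivial over every perfectoid valuation ring $V$ mapping to $Z$.

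If $u$ has characteristic $p$, this holds because they are trivial at the generic point of $Z$. Suppose that $u$ has characteristic zero. If $p\neq0$ in $V$, the automorphisms are determined by their \'etale realization $\rho|_{I_u}$, which is trivial. The case $p=0$ follows by lifting $V$ to mixed characteristic, which is possible as $Z$ is flat. This proves the claim, and with it (1).

The map $\Pi\times\wt T\to\wt T\times_T\wt T$ is integral and surjective, so it is a cover. Let $(\sigma,y)$ and $(\sigma',y)$ be points with values in a test ring $V$ that have the same image. Then $\sigma^{-1}\sigma'\in I_u$, where $u$ is the image under $y$ of the generic point of $\Spec V$. By the claim, the equivariant structure takes the same value at the two points. It therefore descends to a descent datum for $\wt T\to T$, and (2) follows from (S2).
\end{proof}

\subsection{Reducing the structure group}
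The following argument is adapted from \cite[\S4.6]{PR24} and \cite{DvHKZ26}.

Let $\Lambda$ be a $\Z_p$-lattice and $H\subset\GL(\Lambda[1/p])$ a connected reductive subgroup. Assume that $H(\breve\Q_p)\cap\GL(\Lambda\otimes\breve\Z_p)=\HH(\breve\Z_p)$ for a quasi-parahoric model $\HH$. Let $\HH^\circ\subset\HH$ be the associated parahoric model.

\begin{prop}\label{prop-reduce}
Let $T$ be a normal tower and $\pi:T^\diamond_\eta\to\Fl_H$ a map. If the vector shtuka attached to $\pi$ and $\Lambda$ extends to $T$, then so does the $\HH^\circ$-shtuka $\Ps(\pi)$.
\end{prop}
\begin{proof}
Extensions are unique, so we may assume $T=\Spec A$. Let $M$ be the extended vector shtuka. Choose tensors $s_\alpha\in\Lambda^\otimes$ whose stabilizer in $\GL(\Lambda[1/p])$ is $H$. By Proposition \ref{prop-ff} they define tensors $t_\alpha\in M^\otimes$.

Let $\Omega$ and $V$ be as in Lemma \ref{lem-prod}. At each $\omega\in\Omega$, (S4) extends $\Ps(\pi)$ to an $\HH^\circ$-shtuka over $\OO_C$, and this shtuka induces $(M_\omega,t_\alpha)$. Its underlying torsor is trivial, as $W(\OO_C^\flat)$ is strictly henselian. Choose a trivialization, and let $b_\omega\in\HH^\circ(W(\OO_C^\flat)[1/\xi])$ be the Frobenius. The poles of the $b_\omega$ are bounded uniformly in terms of the cocharacter. Hence $b=(b_\omega)$ defines an $\HH^\circ$-shtuka $N_V$ over $V$. It comes with an isomorphism
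\[
(\Lambda\otimes W(V^\flat),s_\alpha,b)\cong(M(V),t_\alpha,\varphi).
\]

Let $R$ be a perfectoid $V\otimes_AV$-algebra. The descent datum of $M$ is an element $\gamma_R\in\GL(\Lambda\otimes W(R^\flat))$ fixing the $s_\alpha$. As $W(R^\flat)$ is $p$-torsion-free, $\gamma_R$ is a point of the Zariski closure $\ov\HH$ of $H$ in $\GL(\Lambda)$. Now $\HH$ is the smoothening of $\ov\HH$, and $\HH(W(R^\flat))=\ov\HH(W(R^\flat))$. Indeed, the smoothening is a composite of dilatations, and factoring through their centers can be checked on geometric points of the reduced ring $R^\flat$; see \cite[Lem.~4.6.1]{PR24}.

So the pushout of $N_V$ to $\HH$ descends to an $\HH$-shtuka $N$ on $T$ that induces $M$. Its \'etale realization is a reduction to $\HH(\Z_p)$ of the trivial $\GL(\Lambda)$-torsor. This is the trivial reduction on the dense set $\Omega$, and so everywhere. The period map of $N$ is $\pi$, as can be checked on $M$. Thus $N$ extends the $\HH$-shtuka $\Ps(\pi)$.

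It remains to see that $\gamma_R$ lies in $\HH^\circ$. For a perfectoid $A$-algebra $R$, the quotient of $N(R)\bmod p$ by $\HH^\circ$ is finite \'etale over $R^\flat$. Lift it to a finite \'etale $W(R^\flat)$-algebra $Q(R)$. With their Frobenius maps, these algebras form a vector shtuka $Q$ on $T$. The trivialization of the \'etale realization of $N$ gives an algebra map from $Q$ to the unit object on the generic fiber. By Proposition \ref{prop-ff} this map extends to $T$.

The extension is a reduction of the torsor $N$ to $\HH^\circ$. At each $\omega$ it agrees with the reduction given by $N_V$, because the two agree on the generic fiber. They therefore agree over $V$. Hence $\gamma_R$ preserves $N_V$, which descends to the required extension.
\end{proof}

\section{Canonical extensions in the Siegel case}\label{sec-siegel}

\subsection{Setup}
Fix $g\ge1$ and an integer $N\ge3$ prime to $p$, and put $\Lambda=\Z_p^{2g}$. Let $\Ag$ be the moduli scheme over $\Z_p$ of principally polarized abelian varieties of dimension $g$ with level $N$ structure. We use the following facts from \cite[IV.6.7, V.2.3, V.2.5]{FC90}.
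\begin{itemize}
\item There are a smooth toroidal compactification $\ov\Ag$ and a semi-abelian scheme $J$ on it that extends the universal abelian scheme.
\item There is a proper map $f:\ov\Ag\to\Ag^{\min}$ with $f_*\OO=\OO$, which is an isomorphism over $\Ag$.
\item $\Ag^{\min}$ is the disjoint union of locally closed subschemes $Z_r$, and $J$ has toric rank $r$ on $f^{-1}(Z_r)$.
\item Along the fiber of $f$ over a geometric point $x$, the principally polarized abelian part of $J$ has a constant isomorphism class $B_x$.
\end{itemize}

Let $\Ag^\natural$ be the normalization of $\Ag^{\min}$ in the tower of full level $p^n$ structures on $\Ag_\eta$. By \cite[Thm.~III.3.18]{Sch15} there is a map $\pi_\HT$ from $(\Ag^\natural)^\diamond_\eta$ to the Grassmannian of $g$-planes in $\Lambda[1/p]$. It sends an abelian variety to its Hodge--Tate filtration.

A $p$-divisible group $\mathbb H$ has a vector shtuka $M(\mathbb H)$, whose generic fiber is given by $T_p\mathbb H$ with its Hodge--Tate filtration. Over a perfectoid ring, this is an equivalence onto the minuscule vector shtukas \cite[Thm.~14.4.1, Thm.~17.5.2]{SW20}.

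\begin{thm}\label{thm-siegel}
The vector shtuka $\Ps(\pi_\HT)$ extends to a minuscule vector shtuka $M$ on $\Ag^\natural$. Let $x$ be a geometric point of $\Ag^\natural_s$ above $Z_r$. Then $M_x$ corresponds to $\mu_{p^\infty}^r\times B_x[p^\infty]\times(\Q_p/\Z_p)^r$.
\end{thm}

\subsection{The completion along a stratum}
Let $\Spec A\subset\Ag^{\min}$ be an affine open in which $Z=Z_r\cap\Spec A$ is closed, with ideal $I$. Let $R$ be the $I$-adic completion of $A$, and put $Y=\ov\Ag\times_{\Ag^{\min}}\Spec R$. The map $A\to R$ is regular, because $A$ is excellent. So $Y$ is normal, and the preimage of $\Ag$ is dense in it.

\begin{lem}\label{lem-raynaud}
There are $p$-divisible groups $\mathbb T\subset\mathbb J$ on $Y$ and $\mathbb B$ on $\Spec R$ with the following properties.
\begin{enumerate}
\item $\mathbb J$ has dimension $g$, and there are compatible closed immersions $\mathbb J[p^n]\to J_Y$.
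\item $\mathbb T$ is multiplicative of height $r$, and $\mathbb J/\mathbb T\cong f^*\mathbb B$.
\item $\mathbb B_x\cong B_x[p^\infty]$ for every geometric point $x$ of $Z$.
\end{enumerate}
\end{lem}
\begin{proof}
On the $I$-adic completion $\widehat Y$ the toric rank of $J$ is constant. So $J$ is there an extension of a principally polarized formal abelian scheme $B$ by a torus \cite[I.2.11, II.2]{FC90}. The $n$-torsion of each of these three groups is finite locally free. As $Y$ is proper over $R$, Grothendieck's existence theorem algebraizes these finite group schemes. It also algebraizes the closed immersion of the middle one into $J_Y$ \cite[5.1.4, 5.4.1]{EGA3}. Taking powers of $p$ for $n$ gives $\mathbb T\subset\mathbb J$, and $\mathbb J/\mathbb T$ algebraizes $B[p^\infty]$.

Now take $n=N$. The algebraization of $B[N]$ is finite \'etale over the normal scheme $Y$. On a dense open it is a subquotient of the constant group $J[N]$. It is therefore constant on each connected component of $Y$. Choosing a basis gives a map from $\widehat Y$ to a fine moduli scheme of principally polarized abelian varieties of dimension $g-r$.

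The geometric fibers of $f$ are connected. This map takes finitely many values on each of them, so it contracts them. The map $\widehat Y\to\Spf R$ is a topological quotient map, and it satisfies $f_*\OO=\OO$ by the theorem on formal functions. Our map therefore factors through $\Spf R$, so $B$ is pulled back from a formal abelian scheme over $\Spf R$. Let $\mathbb B$ be its $p$-divisible group, which is defined over $\Spec R$.
\end{proof}

\begin{construction}\label{const-split}
Put $\Spec\wt R=\Ag^\natural\times_{\Ag^{\min}}\Spec R$. By regularity of $A\to R$, the ring $\wt R$ is a union of normal noetherian rings along finite inclusions. Let $U\subset\Spec\wt R$ be the dense preimage of $\Ag_\eta$.

Over $U$ the level structure identifies $T_pJ$ with $\Lambda$. The flag $T_p\mathbb T\subset T_p\mathbb J\subset\Lambda$ is then a continuous map from $U$ to a profinite set of flags. By normality this map extends to $\Spec\wt R$. The projection from $\GL(\Lambda)$ to the set of flags has a continuous section. So we can split the constant local system on $\Spec\wt R$ as
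\[
\Lambda=\Lambda_{-2}\oplus\Lambda_{-1}\oplus\Lambda_0,\qquad
\Lambda_{-2}|_U=T_p\mathbb T,\quad(\Lambda_{-2}\oplus\Lambda_{-1})|_U=T_p\mathbb J.
\]
Define a $p$-divisible group over $\wt R$ by
\[
\mathbb H=(\Lambda_{-2}\otimes\mu_{p^\infty})\times\mathbb B\times(\Lambda_0\otimes\Q_p/\Z_p).
\]
Over $U$ we have $T_p\mathbb B\cong\Lambda_{-1}$, and the Weil pairing trivializes $\Z_p(1)$. Both isomorphisms extend to $\wt R[1/p]$ by normality. Together they give an isomorphism $T_p\mathbb H\cong\Lambda$ over $\wt R[1/p]$. Let $\pi_{\mathbb H}$ be the resulting period map on $(\Spec\wt R)^\diamond_\eta$.
\end{construction}

\begin{lem}\label{lem-period}
The map $\pi_{\mathbb H}$ is the pullback of $\pi_\HT$.
\end{lem}
\begin{proof}
By Lemma \ref{lem-dense} it suffices to compare the maps at a point $\wt R\to\OO_{C'}$ whose generic point lies in $U$. Here $C'$ is complete and algebraically closed. By properness this point defines $y\in Y(\OO_{C'})$.

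Let $\widehat J_y$ be the $p$-adic completion of $J_y$. By \cite[Prop.~III.3.1]{Sch15}, the Hodge--Tate filtration of the abelian variety $J_{y,C'}$ is the image of that of $\widehat J_y[p^\infty]$. The subgroup $\mathbb J_y\subset\widehat J_y[p^\infty]$ has the same dimension $g$. So this filtration is also that of $\mathbb J_y$.

By functoriality it lies in $(\Lambda_{-2}\oplus\Lambda_{-1})\otimes C'$, contains $\Lambda_{-2}\otimes C'$, and maps into the Hodge--Tate filtration $\mathrm{Fil}(\mathbb B_y)\subset\Lambda_{-1}\otimes C'$. Counting dimensions, it equals $(\Lambda_{-2}\otimes C')\oplus\mathrm{Fil}(\mathbb B_y)$. This is the Hodge--Tate filtration of $\mathbb H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-siegel}]
Finitely many of the sets $Z$, for varying $r$, cover $\Ag^{\min}$. The disjoint union of the corresponding schemes $\Spec R$ is affine, faithfully flat and regular over $\Ag^{\min}$. By Lemma \ref{lem-period}, $M(\mathbb H)$ extends $\Ps(\pi_\HT)$ to each $\Spec\wt R$. Corollary \ref{cor-flat} now gives $M$. Being minuscule is a bound on the poles of $\varphi^{\pm1}$, so it descends. The fibers are given by Lemma \ref{lem-raynaud}(3).
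\end{proof}

\section{Canonical extensions for abelian type}\label{sec-ab}

\subsection{The models}
Consider a connected component of $\Sh_{K,\ov\Q_p}$. After translating by an element of $G(\mathbb A_f)$ and conjugating $K$ and $\GG$, it is the neutral component $\Gamma\backslash X^+$. Let $x$ be a point of the reduced building that is fixed by $\GG(\breve\Z_p)$ and has parahoric $\GG^\circ$.

The construction of $\Ss_K^{\min}$ in \cite{Mad19,Wu25}, with the choices recalled in \cite[\S\S6.1--6.2]{MW26}, provides the following.
\begin{enumerate}
\item[(M1)] There is a Hodge-type datum $(G_1,X_1)$ with a central isogeny $G_1^\der\to G^\der$. It identifies the adjoint data, and it identifies a component of $X_1$ with $X^+$.
\item[(M2)] There is a Hodge embedding $G_1\subset\GSp_{2g}$ such that $G_1(\breve\Q_p)\cap\GL(\Lambda\otimes\breve\Z_p)$ is the stabilizer quasi-parahoric group of $x$.
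\item[(M3)] For every small enough congruence subgroup $\Gamma_1\subset G_1^\der(\Q)$, the normalizations of $\Ss_K^{\min}$ and of $\Ag^{\min}$ in the $\ov\Q_p$-variety $\Gamma_1\backslash X^+$ coincide.
\end{enumerate}
Property (M3) holds because the Hodge-type model is finite over $\Ag^{\min}$, and the components of $\Ss_K^{\min}$ arise from it by finite quotients and normalizations.

\begin{construction}\label{const-cover}
Choose a neat $K_1^p\subset G_1(\mathbb A_f^p)$ inside the principal congruence subgroup of level $N$, such that $K_1^p\cap G_1^\der(\mathbb A_f^p)$ maps into $K^p$. Take the neutral component of $\Sh_{K_1^p}(G_1,X_1)_{\ov\Q_p}$. Its arithmetic groups lie in $G_1^\der(\Q)$ by neatness, so it maps to $\Sh_{K^p}(G,X)$. Let $\Sh^\natural$ be the disjoint union of these schemes over the components of $\Sh_{K,\ov\Q_p}$.

If $(G,X)$ is of Hodge type and $K^p$ lies in the congruence subgroup of level $N$, we may instead take $G_1=G$ and $\Sh^\natural=\Sh_{K^p}$ over $E$. We call this \emph{the Hodge-type case}.

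In either case let $\Ss^\natural$ be the normalization of $\Ss_K^{\min}$ in $\Sh^\natural$. It is a normal tower. By (M3), each of its finitely many pieces has an integral map to some $\Ag^\natural$.
\end{construction}

\subsection{An auxiliary group}
There need not be a map $G_1\to G^c$. We get around this with a local version of a group used by Lovering \cite{Lov17}. In this subsection all groups are over $\Q_p$.

\begin{construction}\label{const-group}
Choose maximal tori $T_1\subset G_1$ and $T\subset G^c$ with the same image in $G^\ad$. Choose Hodge cocharacters $\mu_1$ and $\mu^c$ of these tori with the same image. Let $F\subset\ov\Q_p$ be a finite Galois extension of $\Q_p$ splitting both tori. Let $\mu_F$ be the cocharacter of $T_F=\operatorname{Res}_{F/\Q_p}\mathbb G_m$ attached to the inclusion of $F$.

There are unique maps $r_1:T_F\to T_1$ and $r:T_F\to T$ sending $\mu_F$ to $\mu_1$ and to $\mu^c$. They induce the same map to $G^\ad$, and hence the same action on $G_1^\der$. Put $H=G_1^\der\rtimes T_F$, with the cocharacter $\mu_F$. We have homomorphisms
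\[
H\hookrightarrow G_1\times T_F,\quad(h,t)\mapsto(h\,r_1(t),t),
\qquad
H\to G^c,\quad(h,t)\mapsto\bar h\,r(t).
\]
The group $H$ is reductive with adjoint group $G^\ad$. Over $\ov\Q_p$ we have $\Fl_H=\Fl_{G_1}=\Fl_G$.

Let $\HH^\circ$ be the parahoric model of $H$ at $x$. A parahoric subgroup is the stabilizer of $x$ in the kernel of the Kottwitz map. So $\HH^\circ$ maps to the parahoric models of $G_1$, $T_F$ and $G^c$. By (M2), the stabilizer in $H(\breve\Q_p)$ of the lattice $(\Lambda\oplus\OO_F)\otimes\breve\Z_p$ is bounded, fixes $x$, and contains $\HH^\circ(\breve\Z_p)$. It is therefore quasi-parahoric, with parahoric $\HH^\circ$. Thus Proposition \ref{prop-reduce} applies to $H$ and $\Lambda\oplus\OO_F$.

In the Hodge-type case we use $H=G$ and the lattice $\Lambda$ instead.
\end{construction}

\subsection{Main theorem}

\begin{thm}\label{thm-main}
The period map of $\Sh^\natural$ extends uniquely to $\pi_\HT:(\Ss^\natural)^\diamond_\eta\to\Fl_G$. The $\GG^c$-shtuka $\Ps(\pi_\HT)$ has an extension $\Ps^{\min}$ to $\Ss^\natural$, unique up to unique isomorphism. This extension is bounded by $\mu^c$, and over $\Ss_K$ it is the pullback of $\Ps_K$.
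\end{thm}
\begin{proof}
We work on one piece of $\Ss^\natural$. On $\Sh^\natural$ the period maps of $G$ and of $G_1$ coincide, since both are pulled back from the adjoint Shimura variety. The period map of $G_1$ is the restriction of the Siegel period map \cite[Thm.~2.1.3]{CS17}. The latter is defined on all of $(\Ss^\natural)^\diamond_\eta$. By Lemma \ref{lem-dense}, it lands in the closed subvariety $\Fl_{G_1}$ and is the only extension. This defines $\pi_\HT$.

Regard $\pi_\HT$ as a map to $\Fl_H$. The vector shtuka attached to $\Lambda$ extends to $\Ss^\natural$ by Theorem \ref{thm-siegel}. Outside the Hodge-type case we must also consider $\OO_F$. Its vector shtuka is pulled back from $\Spd C$, so it extends by (S4), because $\Ss^\natural$ lives over $\ov\Z_p$.

Proposition \ref{prop-reduce} now gives an extension $\mathscr N$ of the $\HH^\circ$-shtuka $\Ps(\pi_\HT)$. Let $\Ps^{\min}$ be the pushout of $\mathscr N$ along $\HH^\circ\to\GG^c$. The remaining assertions follow from Lemma \ref{lem-bound} and Proposition \ref{prop-ff}.
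\end{proof}

\section{Canonicity of the minimal compactification}\label{sec-map}

\subsection{Curves with constant shtuka}
Put $k=\ov\F_p$. The Ekedahl--Oort strata of $\Ag_k^{\min}$ are the loci where $\mu_p^r\times B_x[p]\times(\Z/p)^r$ has a fixed isomorphism class, with $r$ allowed to vary. These strata are affine \cite[Theorem C]{Box15}; see also \cite{Oor01}.

\begin{lem}\label{lem-curve}
Let $D$ be a proper integral curve over $k$, and let $\ov D$ be its normalization in an algebraic closure of its function field. Let $h:\ov D\to\Ss^\natural$ be a morphism such that $h^*\Ps^{\min}$ is pulled back from $\Spec k$. Then $h$ is constant.
\end{lem}
\begin{proof}
We first show that the $\HH^\circ$-shtuka $h^*\mathscr N$ is constant. An element of $B(H)$ is determined by its Kottwitz invariant and its adjoint Newton point. Along $\ov D$ the first is constant by connectedness, and the second by hypothesis. So all geometric fibers of the $H$-isocrystal lie in one class $b$.

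By \cite[Thm.~I.2.1]{FS21}, the isocrystal is then the twist of a constant one by a pro-\'etale $J_b(\Q_p)$-torsor. This torsor is trivial, because $\ov D$ is normal with algebraically closed function field. After choosing a trivialization, $h^*\mathscr N$ is given by a map from $\ov D$ to the Witt vector Grassmannian $\mathrm{Gr}^W_{\HH^\circ}$.

Two trivializations of a $G^c$-isocrystal over the connected scheme $\ov D$ differ by a constant. So the composite map $\ov D\to\mathrm{Gr}^W_{\GG^c}$ is constant. Two geometric points in one fiber of $\mathrm{Gr}^W_{\HH^\circ}\to\mathrm{Gr}^W_{\GG^c}$ differ by an element fixing $x$. They are therefore equal if their Kottwitz invariants agree. That invariant is locally constant, so $\ov D\to\mathrm{Gr}^W_{\HH^\circ}$ is constant.

It follows that the pullback to $\ov D$ of the vector shtuka $M$ is constant. By Theorem \ref{thm-siegel}, the image of $\ov D$ in $\Ag^{\min}_k$ lies in one Ekedahl--Oort stratum. This image is complete and irreducible, so it is a point. Since the map from our piece of $\Ss^\natural$ to $\Ag^{\min}$ is integral, $h$ is constant.
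\end{proof}

\subsection{The mapping property}

\begin{thm}\label{thm-map}
Let $T$ be a normal tower over $\OO_E$, and let $f:T_\eta\to\Ss^\natural_\eta$ be an $E$-morphism. Then $f$ extends to $T\to\Ss^\natural$ if and only if $f^*\Ps(\pi_\HT)$ extends to $T$.
\end{thm}
\begin{proof}
If $f$ extends, pull back $\Ps^{\min}$.

Conversely, let $N$ be an extension to $T=\varprojlim T_j$. The map $T_\eta\to\Sh_K^{\min}$ factors through some $T_{i,\eta}$. Let $\Gamma\subset T_i\times_{\OO_E}\Ss_K^{\min}$ be the closure of its graph. The map $\Gamma\to T_i$ is proper, and it is an isomorphism on generic fibers.

Let $T'$ be the normalization of $\Gamma$ in $T_\eta$. It is a normal tower. Since $T\to T_i$ and $\Ss^\natural\to\Ss_K^{\min}$ are integral, $T'$ maps to both $T$ and $\Ss^\natural$. The pullbacks of $N$ and $\Ps^{\min}$ to $T'$ have the same generic fiber. By Proposition \ref{prop-ff} they are isomorphic.

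Suppose that $\Gamma\to T_i$ is not finite. Then its fiber over some $k$-point contains a proper integral curve $D$. This curve is not contracted in $\Ss_K^{\min}$. As $T'\to\Gamma$ is integral and surjective, the map $\ov D\to\Gamma$ lifts to $T'$. The composite $\ov D\to T$ factors through $\Spec k$, because $T\to T_i$ is integral. So $\Ps^{\min}$ is constant on $\ov D$, which contradicts Lemma \ref{lem-curve}.

Thus $\Gamma\to T_i$ is finite and birational, and hence an isomorphism. Then $T'=T$, and $f$ extends.
\end{proof}

\begin{cor}\label{cor-final}
Let $T_0$ be a normal, flat, finite type model of $\Sh_K^{\min}$ over $\OO_E$, and let $T$ be its normalization in $\Sh^\natural$. Then $\Ps(\pi_\HT)$ extends to $T$ if and only if the identity of $\Sh_K^{\min}$ extends to $T_0\to\Ss_K^{\min}$.
\end{cor}
\begin{proof}
By Theorem \ref{thm-map}, we need only descend a map $T\to\Ss_K^{\min}$ to $T_0$. The scheme $T$ is integral over $T_0$, and it surjects onto the closure of the graph in $T_0\times\Ss_K^{\min}$. So this closure is finite and birational over $T_0$, and hence equal to $T_0$.
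\end{proof}

\section{Returning to finite level}\label{sec-finite}

\subsection{Log shtukas}
We need a purity statement.

\begin{lem}\label{lem-purity}
Let $(T,D)$ be a relative normal crossings pair. Every finite \'etale cover of $T\smallsetminus D_s$ extends to $T$.
\end{lem}
\begin{proof}
We may assume that $T$ is smooth over a normal base $B$. Over points of $B$ of codimension at most one, $T$ is regular and $D_s$ has codimension two. By Zariski--Nagata purity, the cover extends to an open $U$ containing the fibers over all such points. The open $U$ is also dense in every fiber.

Now apply \cite[Tag 0EY7]{Stacks}. It says that for a smooth scheme over a noetherian base, finite \'etale covers extend from any fiberwise dense open containing the fibers over the points of depth at most one.
\end{proof}

\begin{thm}\label{thm-log}
Let $(T,D)$ be a relative normal crossings pair, and let $f:T\smallsetminus D\to\Ss_K$ be an $\OO_E$-morphism. Then $f^*\Ps_K$ extends to a log $\GG^c$-shtuka bounded by $\mu^c$ on $T^{\log\Diamond/}$ if and only if $f$ extends to $T\to\Ss_K^{\min}$.
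\end{thm}

\begin{proof}
\emph{Reductions.} The monodromy of $f^*\mathbb P_K$ along each component of $D_\eta$ is unipotent. Indeed, at the generic point of the component $f$ extends to a toroidal compactification of $\Sh_K$, whose boundary monodromy is unipotent \cite[\S5.2]{MW26}. So a log extension exists over $T_\eta$, and it is unique even locally \cite[\S2.3]{MW26}. Integral extensions are then unique by \cite[Theorem C]{MW26}. They also satisfy strict \'etale descent.

Both conditions are therefore \'etale local on $T$, and only the small log diamond matters. We may assume that $T$ is affine, connected and \'etale over $B\times\mathbb A^r$. Put
\[
T_n=T[t_1^{1/p^n},\dots,t_r^{1/p^n}],\qquad T_\infty=\varprojlim T_n,\qquad\Delta=(\varprojlim\mu_{p^n})^r.
\]
We write $D$ also for its preimages. Each $T_n$, with the reduced preimage of $D$, is a relative normal crossings pair. The group scheme $\Delta$ acts on $T_\infty$ over $T$.

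A log shtuka on $T$ gives a shtuka on $T_\infty$, by means of the chart $\mathbb N[1/p]^r$. Conversely, a $\Delta$-equivariant shtuka on $T_\infty$ gives a log shtuka on $T$. To see this, take a perfectoid log point of $T$. The systems of $p$-power roots of the $t_i$ in its log structure form a $\Delta$-torsor for the $v$-topology. This torsor maps equivariantly to $T_\infty^\diamond$, and the shtuka descends along it, functorially in the point.

Let $\Pi$ be the fundamental group of $(T\smallsetminus D)_\eta$. Let $\wt T$ be the normalization of $T_\infty$ in the pullback of the universal cover. Lift $f$ to a map from the universal cover to $\Sh^\natural$. The lift trivializes $f^*\mathbb P_K$, and so it defines $\rho:\Pi\to\GG^c(\Z_p)$.

By Borel's extension theorem \cite{Bor72}, $f_\eta$ extends to $T_\eta\to\Sh_K^{\min}$. By normality we obtain a map $\wt T_\eta\to\Ss^\natural_\eta$. Let $\pi$ be the pullback of $\pi_\HT$ along it. By Lemma \ref{lem-dense}, $\pi$ is $\rho$-equivariant.

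\emph{Necessity.} A log extension gives a shtuka on $T_\infty$, and hence one on $\wt T$. By \cite[Theorem B]{MW26}, its \'etale realization comes from the Kummer \'etale extension of $f^*\mathbb P_K$, which is trivial on $\wt T_\eta$. Its period map is $\pi$ by Lemma \ref{lem-dense}. Theorem \ref{thm-map} now gives a map $\wt T\to\Ss_K^{\min}$. This map descends to $T$ as in Corollary \ref{cor-final}.

\emph{Sufficiency: descent to $T_\infty$.} If $f$ extends, then $\wt T$ maps to $\Ss^\natural$. Let $M$ be the pullback of $\Ps^{\min}$. We are in the situation of \S\ref{subsec-quot} for the map $\wt T\to T_\infty$.

The shtuka $M$ is unramified away from $D$, where it is pulled back from $\Ss_K$. It is also unramified on $\wt T_\eta$. Indeed, unipotent monodromy is pro-$p$, so by Abhyankar's lemma each finite quotient of $f^*\mathbb P_K$ extends to an \'etale cover of some $T_{n,\eta}$.

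Let $t$ be a remaining point, so that $t$ lies above $D_s$. Let $I'\subset I_t$ be an open normal subgroup containing the kernel of the action on $M_t$. Write $\wt T^\sh$ and $T_\infty^\sh=\wt T^\sh/I_t$ for the strict henselizations at $t$ and at its image. By Proposition \ref{prop-quot}(1), $I'$ contains the inertia group of every point of $\wt T^\sh$ outside $D_s$. So $\wt T^\sh/I'\to T_\infty^\sh$ is an $I_t/I'$-torsor outside $D_s$.

This torsor is defined on the complement of $D_s$ in an \'etale neighborhood in some $T_n$. By Lemma \ref{lem-purity} it extends to $T_\infty^\sh$, so it is trivial. But $\wt T^\sh$ is irreducible, and hence $I'=I_t$. The kernel of the action on $M_t$ is closed, so it is all of $I_t$. By Proposition \ref{prop-quot}(2), $M$ descends to a shtuka $M_\infty$ on $T_\infty$.

\emph{Sufficiency: equivariance.} Put $Z=\Delta\times T_\infty$, and let $a,q:Z\to T_\infty$ be the action and the projection. Away from $D$, both $a^*M_\infty$ and $q^*M_\infty$ are pulled back from $\Ss_K$. This gives an isomorphism $\theta$ between them on $Z\smallsetminus D$, which we must extend to $Z$.

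The two \'etale realizations are pro-finite \'etale torsors on the normal scheme $Z_\eta$, so their identification extends across $D$. It respects the period maps by Lemma \ref{lem-dense}. Hence $\theta$ extends to $Z^\diamond_\eta$.

Let $B'$ be the normalization of $\Delta\times B$, and put $Z'=B'\times_BT_\infty$. Each $T_n$ is smooth over $B$, so $Z'$ is a normal tower. It covers $Z$ and has the same generic fiber. By Proposition \ref{prop-ff}, $\theta$ extends to an isomorphism $\theta'$ on $Z'$.

We compare the two pullbacks of $\theta'$ to
\[
Z'\times_ZZ'=(B'\times_{\Delta\times B}B')\times_BT_\infty.
\]
They agree on test rings of characteristic zero, since these factor through the diagonal. On the special fiber they agree outside $D$. The complement of $D$ is dense there, because it is dense in each fiber over $B'\times_{\Delta\times B}B'$. So they agree on the whole perfect special fiber, and $\theta'$ descends to $Z$.

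The cocycle condition holds on the generic fiber. It therefore holds on the normalization of $\Delta^2\times T_\infty$, which is a cover. Thus $M_\infty$ is $\Delta$-equivariant. The resulting log shtuka is bounded by $\mu^c$, because $\Ps^{\min}$ is.
\end{proof}

For smooth $\Sigma$, the model $\Ss_K^\Sigma$ with its boundary is a relative normal crossings pair, and it maps to $\Ss_K^{\min}$ \cite[\S5.1]{MW26}. So Theorem \ref{thm-log} recovers the canonical log shtuka of Mao and Wu.

\subsection{Two counterexamples}

\begin{prop}\label{prop-sharp}
Let $g=3$, and let $p$ be any prime.
\begin{enumerate}
\item Let $K_p'\subset\GSp(\Lambda)$ be any open subgroup. The $K_p'$-equivariant shtuka $M|_{\Ag^\natural_s}$ does not descend to $(\Ag^\natural/K_p')_s$.
\item Let $G=\PGSp_6$ with its reductive model, and let $K^p$ be the image of the principal congruence subgroup of level $N$. Then Theorem \ref{thm-main} is false for the normalization of $\Ss_K^{\min}$ in $\Sh_{K^p}$.
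\end{enumerate}
\end{prop}
\begin{proof}
Choose a symplectic decomposition $\Z^6=L_{-2}\oplus L_{-1}\oplus L_0$ into summands of rank two, with $L_{-2}$ and $L_0$ isotropic and dual to each other. It gives two commuting subgroups of $\Sp(\Lambda)$:
\begin{itemize}
\item $S_\ell=\SL(L_0\otimes\Z_p)$, acting dually on $L_{-2}$ and trivially on $L_{-1}$;
\item $S_h=\Sp(L_{-1}\otimes\Z_p)$, acting trivially on the other summands.
\end{itemize}

The rational boundary component attached to $L_{-2}$ gives a map from the tower of connected modular curves of level $Np^n$ over $\ov\Q_p$ to $\Ag^\natural_\eta$. It extends to a map $Z\to\Ag^\natural$, where $Z$ is the normalization of the affine $j$-line over $\Z_p$ in that tower.

The group $S_h$ acts on $Z$ in the usual way. The group $S_\ell$ fixes $Z$ pointwise, because the dense subgroup of integral matrices congruent to $1$ modulo $N$ does. Let $\mathcal E$ be the universal elliptic curve. By Construction \ref{const-split}, $M|_Z$ is the shtuka of
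\[
(L_{-2}\otimes\mu_{p^\infty})\times\mathcal E[p^\infty]\times(L_0\otimes\Q_p/\Z_p).
\]
On this group, $S_\ell$ acts through $L_{-2}$ and $L_0$. The action of $S_h$ is the one given by descent of $\mathcal E$ to level $N$. Both claims can be checked on Tate modules, by Proposition \ref{prop-ff}. In particular $S_\ell$ acts faithfully on every fiber of $M|_{Z_s}$. This proves (1).

Let $z\in Z_s$ be a supersingular point. The tower is totally ramified at supersingular points \cite[Ch.~13]{KM85}, so $S_h$ fixes $z$. By the description above, $S_h$ acts trivially on $M_z$. The scalar $-1\in\GSp(\Lambda)$ is the product of the elements $-1$ of $S_\ell$ and of $S_h$. It therefore fixes the image of $z$, and it acts on the three summands of $M_z$ by $(-1,1,-1)$. This is not a scalar, so it acts nontrivially on the adjoint shtuka.

Now $\Ag^\natural$ maps to the normalization in (2), by functoriality \cite[Theorem D]{MW26}. This map is invariant under $-1$. Suppose that the extension existed on that normalization. By Proposition \ref{prop-ff}, its pullback would be the adjoint pushout of the Siegel shtuka $\Ps^{\min}$, compatibly with the action of $-1$. Then $-1$ would act trivially on the fiber of this pushout at $z$, a contradiction.
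\end{proof}

\end{document}
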